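\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cL}{\mathbf{L}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mEnd}{\mathcal{E}nd}
\newcommand{\mHom}{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
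\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}

\title{Flops and Localizations of Derived Categories for Threefolds with Log Terminal Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X\to Y$ be a flopping contraction of threefolds with arbitrary canonical Gorenstein singularities. We show that the distinguished component $W$ of the moduli space of perverse point sheaves is a normal crepant model of $Y$, and that the Fourier--Mukai transform exhibits $D^b(X)$ as a Verdier quotient of $D^b(W)$. The transform is an equivalence exactly when $W$ is the flop. On canonical covering stacks the theorem holds for all log terminal threefolds. It fails for log canonical threefolds and for terminal fourfolds.
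\end{abstract}

\section{Introduction}

\subsection{Singularities in the minimal model program}
The minimal model program for a smooth threefold never leaves the class of terminal singularities. Flops, however, exist in the larger classes of canonical and log terminal singularities, which appear as soon as one takes finite quotients or canonical models.

These larger classes are much less explicit. A terminal Gorenstein threefold point is an isolated hypersurface double point. A canonical Gorenstein point can have any multiplicity, need not be isolated, and need not be smoothable. Arguments that rest on the local equation of a terminal point are therefore not available.

\subsection{Flops and derived categories}
Let $f:X\to Y$ be a flopping contraction of threefolds. Bridgeland \cite{Br} constructed a moduli space $M(X/Y)$ of perverse point sheaves. It has a distinguished component $g:W\to Y$, and the universal family defines a Fourier--Mukai type transform
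\[ \Psi:D^b(W)\longrightarrow D^b(X). \]
He proved that if $X$ is smooth, then $W$ is the flop $X^+$ and $\Psi$ is an equivalence. Chen \cite[Theorem 1.1]{Ch} proved the same for terminal Gorenstein $X$, by deforming $X$ inside a smooth fourfold. Kawamata \cite{Ka} and Abramovich--Chen \cite{AC} passed to all terminal threefolds by means of canonical covering stacks.

Van den Bergh \cite[Theorem C]{VdB} proved derived equivalence for Gorenstein flops with one-dimensional fibers in any dimension, provided that $Y$ has canonical hypersurface singularities of multiplicity at most two. Under the same assumption Bodzenta and Bondal \cite{BB} showed that the fiber product gives an equivalence.

In all these theorems the base, or its index-one cover, has only hypersurface double points. We remove this assumption in dimension three. Our main theorem is the following.

\begin{Thm}\label{main}
Let $X$ be a quasi-projective threefold with canonical Gorenstein singularities, and let $f:X\to Y$ be a flopping contraction. Let $g:W\to Y$ be the distinguished component of $M(X/Y)$ {\rm(see Appendix~\ref{app})}. Then
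\begin{enumerate}
\item[\rm(1)] $W$ is normal, it has canonical Gorenstein singularities, and $K_W=g^*K_Y$;
\item[\rm(2)] $\Psi$ is a Verdier localization, that is, it induces an equivalence
\[ D^b(W)/\ker\Psi\;\cong\;D^b(X), \]
and the objects of $\ker\Psi$ are supported on the two-dimensional fibers of $g$;
\item[\rm(3)] $\Psi$ is an equivalence $\iff$ $g$ contracts no divisor $\iff$ $W\cong X^+$ over $Y$.
\end{enumerate}
\end{Thm}

If $X$ is terminal, then so is $Y$. In that case (1) forces $g$ to be small and $W$ to be terminal, and we recover Chen's theorem, with a different proof. For canonical $X$ the morphism $g$ can contract a divisor (Example~\ref{exquadric}). So Chen's statement does not extend word for word, and the quotient in (2) is necessary.

\subsection{Log terminal flops}
Now let $X$ be any log terminal threefold, and let $\mX\to\mY$ be the morphism of canonical covering stacks induced by $f$. As in \cite{AC}, the moduli spaces of the index-one covers glue to a stack $g:\mW\to\mY$, and there is a transform $\Psi:D^b(\mW)\to D^b(\mX)$.

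\begin{Thm}\label{klt}
Let $f:X\to Y$ be a flopping contraction of quasi-projective log terminal threefolds. Then $\mW$ is normal, has canonical Gorenstein singularities and is crepant over $\mY$, and $\Psi$ is a Verdier localization. Moreover, $\Psi$ is an equivalence if and only if $g$ contracts no divisor, if and only if $\mW$ is the canonical covering stack of $X^+$.
\end{Thm}

\subsection{Reduction to a blow-up}
Let $F$ be a torsion free coherent sheaf of rank $r$ on a variety $Y$. The Grassmannian of rank $r$ locally free quotients of $F$ is isomorphic to $Y$ over the open set where $F$ is locally free. The \emph{blow-up} $g:\Bl_FY\to Y$ is the closure of this open set in the Grassmannian. The sheaf $\mF=g^*F/\text{torsion}$ is the tautological bundle, and $\det\mF$ is $g$-ample.

Van den Bergh constructed a relative tilting bundle $\mO_X\oplus\mM$ on $X$. Put $F=f_*(\mM^*)$.

\begin{Prop}[see Proposition~\ref{blowup}]\label{blowup0}
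We have $W\cong\Bl_FY$. The tilting equivalence identifies $\Psi$ with $\R g_*((\mO_W\oplus\mF)\otimes-)$.
\end{Prop}

This translation is essentially known. Karmazyn \cite{Kar} describes perverse point sheaves as quiver representations. In the terminal case, Gustavsen and Ile \cite{GI} obtain the flop as the blow-up of a module, as conjectured by Curto and Morrison.

\subsection{Blow-ups of modifying modules}
The only property of $F$ that we use is that $\mEnd(\mO_Y\oplus F)$ is maximal Cohen--Macaulay. In the terminology of Iyama and Wemyss \cite{IW}, the module $\mO_Y\oplus F$ is \emph{modifying}. Most of our work goes into the next theorem.

\begin{Thm}[see Sections~\ref{sec:van} and~\ref{sec:crep}]\label{key}
Let $Y$ be a threefold with canonical Gorenstein singularities. Let $F$ be a reflexive sheaf such that $\mEnd(\mO_Y\oplus F)$ is maximal Cohen--Macaulay, and let $g:W=\Bl_FY\to Y$. Then $W$ is normal with canonical Gorenstein singularities, $K_W=g^*K_Y$, and
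\[ \R g_*\mEnd(\mO_W\oplus\mF)=\mEnd(\mO_Y\oplus F). \]
\end{Thm}

When the endomorphism algebra has finite global dimension, this follows from the theorem of Bridgeland--King--Reid \cite{BKR} in the form given in \cite{VdB2}. That proof applies the intersection theorem to a complex whose length is bounded by the global dimension, and there is no such bound here. For blow-ups of modules in relative dimension one, see \cite{GI} and \cite{To}.

We argue instead on a resolution of $W$. There $r$ general sections of $\mF$ degenerate along a smooth surface $S$, and their cokernel is a line bundle $B$ on $S$. Informally, a class in $H^1(S,\mO_S)$ deforms $B$ and hence deforms $F$. The hypothesis makes this deformation of $F$ trivial, so the sections of $B$ survive every first order deformation of $B$. This forces $H^1(S,B)=0$. Lemma~\ref{petri} is the precise form of this argument. Normality then comes from the base point free pencil trick on $S$, and crepancy from Riemann--Roch on the discrepancy divisor.

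Two ideas here are borrowed. The bundle $\mF$ and its degeneracy locus are the tools of Artin and Verdier \cite{AV} for surfaces. The link between endomorphisms of a bundle and the Petri map of its degeneracy locus comes from Lazarsfeld \cite{La}.

\subsection{From vanishing to localization}
Theorem~\ref{key} gives $\Psi$ a fully faithful left adjoint on bounded above complexes. Since $X$ is singular, this adjoint need not preserve bounded complexes. We correct it by a truncation, using that the fibers of $g$ have dimension at most two (Proposition~\ref{loc}). For the functor $\R g_*$ itself, localization was proved by Bondal--Kapranov--Schechtman \cite{BKS} for one-dimensional fibers, and by Shen--Sun \cite{SS} in cohomological dimension two. Proposition~\ref{loc} is the analogue of the latter result with a vector bundle in place of $\mO_W$.

\subsection{Comments}
Theorem~\ref{klt} covers all log terminal threefolds, and neither of the two obvious enlargements of this range is possible. For a log canonical threefold with hypersurface singularities, both the crepancy of $g$ and the localization property can fail (Example~\ref{exk3}). For a fourfold with a single terminal Gorenstein point, crepancy can fail (Example~\ref{exfour}). We do not know whether part (2) alone remains true for canonical Gorenstein varieties of higher dimension.

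\subsection{Plan of the paper}
Section~\ref{sec:mod} identifies $W$ with a blow-up. Section~\ref{sec:van} contains the vanishing theorem, and Section~\ref{sec:crep} completes the proof of Theorem~\ref{key}. We prove Theorem~\ref{main} in Section~\ref{sec:loc} and Theorem~\ref{klt} in Section~\ref{sec:klt}. The examples are in Section~\ref{sec:ex}. The appendix states the results on perverse coherent sheaves that we quote.

\subsection{Notation}
We work over $\CC$. The categories $D^b$ and $D^-$ consist of complexes with coherent cohomology. The dual of a sheaf or module $G$ is $G^*$.

A \emph{flopping contraction} is a small projective birational morphism $f:X\to Y$ of normal quasi-projective varieties with $K_X$ numerically $f$-trivial. We make no assumption on the relative Picard number. Suppose that $X$ is log terminal. The base point free theorem gives $K_X=f^*K_Y$, with $K_Y$ Cartier if $K_X$ is. So $Y$ is log terminal, and it is canonical Gorenstein if $X$ is. Log terminal singularities are rational, so $\R f_*\mO_X=\mO_Y$. See \cite{KM} for these facts.

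For an $f$-ample divisor $H$, the \emph{flop} $X^+\to Y$ is the small projective modification, with $X^+$ normal, on which the transform of $-H$ is relatively ample. Our statements hold for every choice of $H$.

\section{The moduli space as a blow-up}\label{sec:mod}

In this section $f:X\to Y$ is any small projective birational morphism of normal quasi-projective varieties satisfying conditions (B.1) and (B.2) of the appendix. Let $\mM$ be an admissible bundle of rank $r$ (Definition~\ref{adm}), and put
\[ \mP=\mO_X\oplus\mM,\qquad \Lambda=f_*\mEnd(\mP),\qquad F=f_*(\mM^*). \]
Theorem~\ref{vdb} gives an equivalence $\Theta=\R f_*(\mP^*\otimes-):D^b(X)\to D^b(\Lambda)$. If $e\in\Lambda$ is the projection onto $\mO_X$, then $\Theta(\mO_X)=e\Lambda=\mO_Y\oplus F$. Since $f$ is small, $F$ and $\Lambda$ are reflexive, and therefore
\begin{equation}\label{lambda}
\Lambda^{\rm op}=\mEnd(\mO_Y\oplus F).
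\end{equation}

\begin{Prop}[= Proposition~\ref{blowup0}]\label{blowup}
There is an isomorphism $W\cong\Bl_FY$ over $Y$. The bundle $\mV=\mO_W\oplus\mF$ is a quotient $\Lambda$-module of $g^*(e\Lambda)$, and
\[ \Theta\circ\Psi\cong\R g_*(\mV\otimes-). \]
\end{Prop}

\begin{proof}
Let $T$ be a scheme of finite type. Theorem~\ref{vdb} applies to $T\times X\to T\times Y$ and the pullback of $\mM$. The resulting equivalence $\Theta_T$ commutes with derived restriction to the points of $T$. It therefore takes a family of perverse point sheaves to a $T$-flat $\mO_T\boxtimes\Lambda$-module $\mV_T$. Each fiber $\mV_t$ is a quotient of $e\Lambda$ of length $r+1$, and $\mV_te$ has length one.

It follows that $\mV_Te$ is a line bundle on the graph of a morphism $\gamma:T\to Y$. After twisting the family we may assume that $\mV_Te=\mO_T$. The action map $\gamma^*(e\Lambda)\to\mV_T$ is surjective on fibers, hence surjective. Thus $\mV_T=\mO_T\oplus\mF_T$, where $\mF_T$ is a locally free quotient of $\gamma^*F$ of rank $r$.

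Conversely, take such a quotient whose kernel is a $\Lambda$-submodule of $\gamma^*(e\Lambda)$. This is a closed condition on the Grassmannian of $F$. Applying $\Theta_T^{-1}$ gives a family of perverse quotients of $\mO_X$, whose numerical class is locally constant on $T$.

Hence $M(X/Y)$ is a closed subscheme of the Grassmannian. It contains the open subset of $Y$ over which $f$ is an isomorphism, and both $W$ and $\Bl_FY$ are the closure of this subset. Finally, $\Theta_W$ takes the universal family to $\mV$, placed on the graph of $g$. The last assertion follows from the projection formula.
\end{proof}

\section{A vanishing theorem}\label{sec:van}

Theorem~\ref{key} is local on $Y$. In this section and the next we replace $Y$ by $\Spec R$, where $(R,\mathfrak m)$ is the local ring at a closed point $y$. We put $U=Y\setminus\{y\}$. By assumption
\begin{equation}\label{cm}
R,\quad F,\quad F^*,\quad \End_R(F)\qquad\text{have depth }3.
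\end{equation}

We use the following combination of Grothendieck duality and local duality. Let $T$ be regular and projective over a local ring essentially of finite type over $\CC$. Suppose that $T$ has dimension $d$ at each closed point, and let $E$ be its closed fiber. Then for every vector bundle $\mG$ on $T$,
\begin{equation}\label{dual}
H^i_E(T,\mG)\ \text{ is the Matlis dual of }\ H^{d-i}(T,\mG^*\otimes\omega_T).
\end{equation}

\subsection{A resolution}

\begin{Lem}\label{res}
There is a projective resolution $\pi:Z\to Y$, with closed fiber $E$, such that
\begin{enumerate}
\item[\rm(1)] $\mF=\pi^*F/\text{\rm torsion}$ is locally free;
\item[\rm(2)] $\omega_Z\cong\mO_Z(K)$, where the discrepancy divisor $K$ is effective and supported on $E$;
\item[\rm(3)] $R^1\pi_*\mEnd(\mO_Z\oplus\mF)$ vanishes on $U$.
\end{enumerate}
\end{Lem}

\begin{proof}
The scheme $U$ has dimension two, and its finitely many singular points are rational double points. So its minimal resolution $\widetilde U\to U$ is crepant. We first check (1) and (3) on $\widetilde U$, following \cite{AV}.

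Let $T$ be the minimal resolution of the local ring at a singular point $u\in U$. Let $E_T$ be its closed fiber, and let $\mF_T$ be the pullback of $F$ modulo torsion. This sheaf is globally generated and $H^1(\mO_T)=0$, so $H^1(\mF_T)=0$. Since $F$ is reflexive,
\[ H^0(T,\mF_T)=H^0(T,\mF_T^{**})=H^0(T\setminus E_T,\mF_T)=F_u. \]
Hence the finite length sheaf $\mF_T^{**}/\mF_T$ has no sections. So $\mF_T$ is reflexive, and therefore locally free. We also get $H^1_{E_T}(\mF_T)=0$, so $H^1(\mF_T^*)=0$ by \eqref{dual}. The bundle $\mEnd(\mF_T)$ is a quotient of a sum of copies of $\mF_T^*$, so its $H^1$ vanishes too.

Write $\widetilde U$ as the blow-up of an ideal sheaf on $U$. Extend this ideal to $Y$ and blow it up. Then blow up the pullback of $F$ modulo torsion, and resolve the singularities. The last two steps can be done without changing $\widetilde U$. The divisor $K$ is effective because $Y$ is canonical.
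\end{proof}

Put $Z^\circ=Z\setminus E$. We call $\mO_Z$, $\mF$, $\mF^*$ and $\mEnd(\mF)$ the \emph{basic bundles}. They correspond, in this order, to the four modules in \eqref{cm}. The dual of a basic bundle is basic. Note that $H^3(Z,-)$ vanishes on coherent sheaves, so $H^2(Z,-)$ is right exact. Also, $\mO_Z$ and $\mO_Z(K)$ have no higher cohomology, by rationality and Grauert--Riemenschneider vanishing.

\begin{Lem}\label{basic}
Let $\mG$ be a basic bundle and let $G$ be the corresponding module.
\begin{enumerate}
\item[\rm(1)] $H^0(Z,\mG)=H^0(Z,\mG(K))=H^0(Z^\circ,\mG)=G$, and $H^1(Z^\circ,\mG)=0$.
\item[\rm(2)] $H^1(Z,\mG)$ is Matlis dual to $H^2(Z,\mG^*(K))$, and $H^1(Z,\mG(K))$ is Matlis dual to $H^2(Z,\mG^*)$.
\item[\rm(3)] The restriction map $H^2(Z,\mF^*)\to H^2(Z^\circ,\mF^*)$ is zero.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Pullback modulo torsion is a functor, so there are inclusions
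\[ G\subset H^0(Z,\mG)\subset H^0(Z,\mG(K))\subset H^0(Z^\circ,\mG). \]
They are equalities, because $G$ is reflexive and $\pi$ is an isomorphism over the complement of a subset of codimension two. By Lemma~\ref{res}(3), for $i\geq1$ we have
\begin{equation}\label{punct}
H^i(Z^\circ,\mG)=H^i(U,G)=H^{i+1}_{\mathfrak m}(G).
\end{equation}
For $i=1$ this is zero by \eqref{cm}.

(2) By (1) and the local cohomology sequence, $H^1(Z,\mG)=H^1_E(Z,\mG)$, and likewise for $\mG(K)$. Now apply \eqref{dual}.

(3) Consider the exact sequence
\[ H^2(Z,\mF^*)\longrightarrow H^2(Z^\circ,\mF^*)\stackrel{\alpha}{\longrightarrow}H^3_E(Z,\mF^*)\longrightarrow0. \]
The first term has finite length, since the fibers of $\pi$ over $U$ have dimension at most one. The second is $H^3_{\mathfrak m}(F^*)$ by \eqref{punct}, and its Matlis dual is the completion $\widehat F$. By \eqref{dual} and (1), the Matlis dual of the third is also $\widehat F$. So the dual of $\alpha$ is an injection $\widehat F\to\widehat F$ with cokernel of finite length. Since $\widehat F$ has depth at least two, this cokernel is zero. Hence $\alpha$ is injective.
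\end{proof}

\subsection{The degeneracy surface}
Let $r=\rk F$ and $L=\det\mF$. Fix a finite-dimensional $\CC$-subspace generating $F$, and choose general elements $s_1,\dots,s_r$ of it. They define a map $\varphi:\mO_Z^{\,r}\to\mF$. Let $S\in|L|$ be the divisor of $\det\varphi$, and put $S^\circ=S\setminus E$.

Matrices of corank at least two have codimension four. Since $\mF$ is globally generated, Bertini's theorem shows that $S$ is regular and that $\varphi$ has corank one along $S$. Thus in suitable local bases
\begin{equation}\label{diag}
\varphi={\rm diag}(1,\dots,1,t),
\end{equation}
where $t$ is an equation of $S$. Moreover, no component of $S$ is $\pi$-exceptional. We allow $S$ to be disconnected or empty.

In particular $\dim(S\cap E)\leq1$. So $H^2$ vanishes on coherent sheaves supported on $S$, and $H^1(S,-)$ is right exact. Each component of $S$ is birational onto its image in $Y$, so $H^1(S,\omega_S)=0$ by Grauert--Riemenschneider vanishing. By \eqref{dual} this gives $H^1_{S\cap E}(\mO_S)=0$, and hence
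\begin{equation}\label{inj}
H^1(S,\mO_S)\longrightarrow H^1(S^\circ,\mO_S)\quad\text{is injective.}
\end{equation}

The cokernels of $\varphi$ and of its transpose are globally generated line bundles $B$ and $A$ on $S$:
\begin{gather}
0\longrightarrow\mO_Z^{\,r}\longrightarrow\mF\longrightarrow B\longrightarrow0,\label{seqB}\\
0\longrightarrow\mF^*\longrightarrow\mO_Z^{\,r}\longrightarrow A\longrightarrow0.\label{seqA}
\end{gather}
Tensoring \eqref{seqB} with $\mF^*$ gives
\begin{equation}\label{seqEnd}
0\longrightarrow(\mF^*)^{\oplus r}\longrightarrow\mEnd(\mF)\longrightarrow\mF^*\otimes B\longrightarrow0.
\end{equation}
There is also an exact sequence on $S$,
\begin{equation}\label{four}
0\longrightarrow\mO_S\stackrel{\iota}{\longrightarrow}\mF^*\otimes B\longrightarrow B^{\oplus r}\stackrel{\mu}{\longrightarrow}L|_S\longrightarrow0.
\end{equation}
Here $\iota(1)$ is the quotient map $\mF\to B$, and the middle arrow is composition with $\varphi$. For local sections $b_i$ of $\mF$ with images $\bar b_i$ in $B$, we set
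\begin{equation}\label{mu}
\mu(\bar b_1,\dots,\bar b_r)=\sum_i\,(s_1\wedge\dots\wedge s_{i-1}\wedge b_i\wedge s_{i+1}\wedge\dots\wedge s_r)|_S .
\end{equation}
Thus $\mu$ is induced by the derivative of the determinant at $\varphi$. In the bases \eqref{diag} it is the projection to the last factor, and exactness of \eqref{four} is clear. Comparing with \eqref{seqA}, we see that $L|_S\cong A\otimes B$. Put
\[ \mC={\rm coker}\,\iota=\ker\mu. \]

\begin{Lem}\label{petri}
The map $\iota_*:H^1(S,\mO_S)\to H^1(S,\mF^*\otimes B)$ is zero.
\end{Lem}

\begin{proof}
\textbf{Step 1.} \emph{The restriction $H^1(S,\mF^*\otimes B)\to H^1(S^\circ,\mF^*\otimes B)$ is zero.}

The connecting maps of \eqref{seqEnd} give a commutative square
\[ \xymatrix{H^1(S,\mF^*\otimes B)\ar[r]\ar[d]&H^2(Z,\mF^*)^{\oplus r}\ar[d]\\
H^1(S^\circ,\mF^*\otimes B)\ar[r]&H^2(Z^\circ,\mF^*)^{\oplus r}.} \]
The right arrow is zero by Lemma~\ref{basic}(3). The bottom arrow is injective because $H^1(Z^\circ,\mEnd(\mF))=0$.

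\medskip\noindent
\textbf{Step 2.} \emph{Every section of $\mC$ over $S^\circ$ extends to $S$.}

Since $H^1(Z^\circ,\mO_Z)=0$, every section of $B$ over $S^\circ$ lifts to $H^0(Z^\circ,\mF)=H^0(Z,\mF)$. So it extends to $S$. A section of $\mC$ over $S^\circ$ therefore extends to a section of $B^{\oplus r}$. The extension is killed by $\mu$, because $S^\circ$ is dense in $S$.

\medskip\noindent
\textbf{Step 3.} Let $\partial$ be the connecting map of $0\to\mO_S\to\mF^*\otimes B\to\mC\to0$, and take $\xi\in H^1(S,\mO_S)$. By Step 1, $\iota_*\xi$ vanishes on $S^\circ$. So $\xi|_{S^\circ}=\partial c$ for some $c\in H^0(S^\circ,\mC)$. Extend $c$ to $S$ by Step 2. Then $\xi-\partial c$ vanishes on $S^\circ$, so $\xi=\partial c$ by \eqref{inj}. Hence $\iota_*\xi=0$.
\end{proof}

\subsection{Vanishing}

\begin{Prop}\label{van}
For every basic bundle $\mG$ and every $i>0$,
\[ H^i(Z,\mG)=H^i(Z,\mG(K))=0. \]
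\end{Prop}

\begin{proof}
\textbf{Step 1.} $H^1(Z,\mF)=0$.

For $s\in F$, the section $\bar s:\mO_S\to B$ is the composite of $\iota$ with the evaluation map $\mF^*\otimes B\to B$ at $s$. By Lemma~\ref{petri} it induces zero on $H^1$. Finitely many such sections give a surjection $\mO_S^{\,n}\to B$. The induced map on $H^1$ is then both zero and surjective. So $H^1(S,B)=0$, and \eqref{seqB} gives the claim.

\medskip\noindent
\textbf{Step 2.} $H^2(Z,\mF^*)=0$.

The adjugate of $\varphi$ is a map $a:L^{-1}\to\mHom(\mF,\mO_Z^{\,r})=(\mF^*)^{\oplus r}$. It fits in a morphism of exact sequences
\[ \xymatrix{0\ar[r]&L^{-1}\ar[r]^{\det\varphi}\ar[d]_a&\mO_Z\ar[r]\ar[d]^{1\mapsto{\rm id}}&\mO_S\ar[r]\ar[d]^{\iota}&0\\
0\ar[r]&(\mF^*)^{\oplus r}\ar[r]&\mEnd(\mF)\ar[r]&\mF^*\otimes B\ar[r]&0.} \]
The connecting map $H^1(\mO_S)\to H^2(L^{-1})$ is surjective, since $H^2(\mO_Z)=0$. By Lemma~\ref{petri}, each component $a_j:L^{-1}\to\mF^*$ of $a$ therefore induces zero on $H^2$.

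On the other hand, the map $(a_1,\dots,a_r):(L^{-1})^{\oplus r}\to\mF^*$ is an isomorphism outside $S$. Its cokernel is supported on $S$ and so has no $H^2$. Hence this map is surjective on $H^2$, which proves the claim.

\medskip\noindent
\textbf{Step 3.} By Lemma~\ref{basic}(2) it suffices to prove the proposition for $i=2$. We know it for $\mO_Z$ and $\mO_Z(K)$. Step 2 gives it for $\mF^*$. Step 1 and Lemma~\ref{basic}(2) give it for $\mF^*(K)$. The four remaining bundles are obtained from these by tensoring with $\mF$. As $\mF$ is globally generated and $H^2$ is right exact, they have no $H^2$ either.
\end{proof}

\section{Normality and crepancy}\label{sec:crep}

We keep the notation of Section~\ref{sec:van}. Let $J$ be the image of $\bigwedge^rF\to H^0(Z,L)$, and let $J^k\subset H^0(Z,L^k)$ be its powers. The Pl\"ucker embedding gives
\[ W=\Bl_FY=\Proj\bigoplus_{k\geq0}J^k. \]
There is a birational morphism $h:Z\to W$ along which the tautological bundle pulls back to $\mF$. In particular $L$ is the pullback of an ample line bundle on $W$.

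\subsection{Normality}

\begin{Prop}\label{normal}
We have $J^k=H^0(Z,L^k)$ for all $k\geq0$. Hence $W$ is normal.
\end{Prop}

\begin{proof}
By Proposition~\ref{van} and \eqref{seqB}--\eqref{seqEnd}, the sheaves $A$, $B$ and $\mF^*\otimes B$ have no $H^1$. By right exactness, $H^1(S,\mC)=0$. Since $A$ and $B$ are globally generated, right exactness also gives
\begin{equation}\label{AB}
H^1(S,A^i\otimes B^j)=0\qquad\text{for }i,j\geq0,\ (i,j)\neq(0,0).
\end{equation}
The vanishing of $H^1(\mC)$ makes $\mu$ surjective on global sections. The map $F\to H^0(B)$ is also surjective. So \eqref{mu} shows that $J\to H^0(S,L)$ is surjective.

Let $N$ be a globally generated line bundle on $S$. Two general sections generate $N$ along $S\cap E$, because this set has dimension at most one. They then generate $N$ everywhere, since $S$ is proper over the local scheme $Y$. The Koszul sequence $0\to N^{-1}\to\mO_S^{\,2}\to N\to0$ shows that, for a line bundle $N'$, the map
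\[ H^0(N)\otimes H^0(N')\longrightarrow H^0(N\otimes N') \]
is surjective whenever $H^1(N'\otimes N^{-1})=0$.

Let $k\geq1$. By \eqref{AB} this applies to $(N,N')=(B,A^k\otimes B^k)$ and then to $(A,A^k\otimes B^{k+1})$. Since $L|_S\cong A\otimes B$, the multiplication
\[ H^0(S,L)\otimes H^0(S,L^k)\longrightarrow H^0(S,L^{k+1}) \]
is surjective. Thus $J^k\to H^0(S,L^k)$ is surjective for every $k\geq1$, and so
\[ H^0(Z,L^k)=J^k+\det\varphi\cdot H^0(Z,L^{k-1}). \]
As $\det\varphi\in J$, the first assertion follows by induction on $k$. The section ring of a line bundle on a normal integral scheme is normal, so $W$ is normal.
\end{proof}

\subsection{Crepancy}

\begin{Prop}\label{crepant}
Every component of $K$ is contracted by $h$.
\end{Prop}

\begin{proof}
Let $\mG$ be a basic bundle. By Lemma~\ref{basic}(1) and Proposition~\ref{van}, the inclusion $\mG\to\mG(K)$ is an isomorphism on all cohomology groups. Therefore
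\begin{equation}\label{chi}
\chi(\mG\otimes\mO_K(K))=0.
\end{equation}
The divisor $K$ is projective over $\CC$. So we may compute this number by Hirzebruch--Riemann--Roch, after spreading $Z$ out to a smooth variety. We have $\ch(\mO_K(K))=K+\frac12K^2+\cdots$ and ${\rm td}(Z)=1-\frac12K+\cdots$. The terms involving $c_1(\mG)$ cancel, and we get
\[ \chi(\mG\otimes\mO_K(K))=\rk(\mG)\,\chi(\mO_K(K))+\ch_2(\mG)\cdot K. \]
Applying \eqref{chi} to $\mO_Z$, $\mF$ and $\mEnd(\mF)$ gives
\[ \ch_2(\mF)\cdot K=\ch_2(\mEnd(\mF))\cdot K=0. \]
But $\ch_2(\mEnd(\mF))=2r\ch_2(\mF)-c_1(\mF)^2$, so $L^2\cdot K=0$.

For a component $D$ of $K$ we have $L^2\cdot D\geq0$, with equality only if $\dim h(D)<2$. Since $K$ is effective, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{key}]
By Proposition~\ref{normal}, $W$ is normal. By Proposition~\ref{crepant},
\[ K_W=h_*K_Z=g^*K_Y+h_*K=g^*K_Y. \]
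So $K_W$ is Cartier, and every divisor has the same discrepancy over $W$ as over $Y$. Thus $W$ is canonical. Its singularities are then rational, hence Cohen--Macaulay, so $W$ is Gorenstein and $\R h_*\mO_Z=\mO_W$. By the projection formula, the cohomology of $\mEnd(\mO_W\oplus\mF)$ can be computed on $Z$. There it is given by Lemma~\ref{basic}(1) and Proposition~\ref{van}.
\end{proof}

\section{Localizations of derived categories}\label{sec:loc}

\subsection{Fibers of dimension at most two}

\begin{Prop}\label{loc}
Let $g:W\to Y$ be a projective morphism of varieties with fibers of dimension at most two. Let $\mQ$ be a vector bundle with $R^ig_*\mEnd(\mQ)=0$ for $i>0$, and put $\Lambda=g_*\mEnd(\mQ)$. Then
\[ T=\R g_*(\mQ^*\otimes-):D^b(W)\longrightarrow D^b(\Lambda) \]
is a Verdier localization.
\end{Prop}

\begin{proof}
\textbf{Step 1.} On $D^-$, the functor $T$ has the left adjoint $\Phi=g^{-1}(-)\otimes^{\cL}_{g^{-1}\Lambda}\mQ$. We claim that the unit $P\to T\Phi(P)$ is an isomorphism. This is local on $Y$, so we may represent $P$ by a bounded above complex of finite free $\Lambda$-modules. For $P=\Lambda$ the claim is the hypothesis. The general case follows because $g_*$ has finite cohomological dimension. Hence $T$ induces an equivalence $D^-(W)/\ker T\cong D^-(\Lambda)$.

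\medskip\noindent
\textbf{Step 2.} Write $T^i=R^ig_*(\mQ^*\otimes-)$, so that $T^i=0$ for $i>2$. \emph{Every coherent sheaf $\mG$ has a coherent subsheaf $\mG'$ with $T^2(\mG')=0$ and $T^0(\mG/\mG')=0$.}

Choose $\mG'$ maximal among the coherent subsheaves with $T^2(\mG')=0$. Locally over $Y$, the image of the evaluation map $g^*T^0(\mG/\mG')\otimes\mQ\to\mG/\mG'$ is a quotient of a sum of copies of $\mQ$. So it is killed by $T^2$, and the same holds for its preimage in $\mG$. By maximality the image is zero, which means that $T^0(\mG/\mG')=0$.

\medskip\noindent
\textbf{Step 3.} \emph{Let $\mK\in D^-(W)$, and suppose that $H^i(T\mK)=0$ for $i\leq n+1$. Then there is a distinguished triangle}
\[ \mK'\longrightarrow\mK\longrightarrow\mK''\longrightarrow\mK'[1] \]
\emph{with $\mK'\in D^{\leq n}$, $\mK''\in D^{\geq n}$ and $T\mK'=0$. In particular $\mK''$ is bounded.}

Apply Step 2 to $\mG=H^n(\mK)$. Define $\mK'$ by the triangle $\mK'\to\tau_{\leq n}\mK\to(\mG/\mG')[-n]$, and let $\mK''$ be the cone of $\mK'\to\mK$. Then $\mK'\in D^{\leq n}$ with $H^n(\mK')=\mG'$, and $\mK''\in D^{\geq n}$ with $H^n(\mK'')=\mG/\mG'$. The choice of $\mG'$ gives
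\[ T\mK'\in D^{\leq n+1},\qquad T\mK''\in D^{\geq n+1}. \]
For $i\leq n+1$, the outer terms of the exact sequence
\[ H^{i-1}(T\mK'')\longrightarrow H^i(T\mK')\longrightarrow H^i(T\mK) \]
vanish. So $T\mK'=0$.

\medskip\noindent
\textbf{Step 4.} Given $P\in D^b(\Lambda)$, apply Step 3 to $\mK=\Phi(P)$ with $n\ll0$. Then $P\cong T\mK''$. So $T$ is essentially surjective on bounded categories.

Next take a morphism $\mK\to\mE$ with $\mK\in D^-(W)$, $T\mK=0$ and $\mE\in D^b(W)$. Apply Step 3 with $n$ so small that $\mE\in D^{>n}$. Then $\Hom(\mK',\mE)=0$, so the morphism factors through $\mK''$, which is bounded and killed by $T$. This factorization property implies that
\[ D^b(W)/(D^b(W)\cap\ker T)\longrightarrow D^-(W)/\ker T \]
is fully faithful \cite[Proposition 10.2.6]{KS}. Together with Step 1, this proves the proposition.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{main}]
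We use the notation of Section~\ref{sec:mod}. By Theorem~\ref{vdb}(2) and \eqref{lambda}, the sheaf $\mEnd(\mO_Y\oplus F)$ is maximal Cohen--Macaulay. So Theorem~\ref{key} applies to $W=\Bl_FY$, and (1) follows.

Theorem~\ref{key} also gives $\R g_*\mEnd(\mV^*)=\Lambda$. Since $g$ is birational, its fibers have dimension at most two. By Proposition~\ref{loc} with $\mQ=\mV^*$ and Proposition~\ref{blowup}, the functor $\Psi$ is a Verdier localization.

Consider the open subset of $Y$ over which the fibers of $g$ have dimension at most one. There $g$ satisfies (B.1) and (B.2), and $\mF$ is an admissible bundle for $g$, both by Theorem~\ref{key}. By Theorem~\ref{vdb}(1), the functor $\R g_*(\mV\otimes-)$ kills no nonzero object over this open set. This completes (2).

For (3), note that $f$ and $g$ are isomorphisms outside a finite subset of $Y$. So $g$ is small if and only if it has no two-dimensional fiber.

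Suppose that $g$ is small. Then $\Psi$ is an equivalence by (2). Given an $f$-ample divisor $H$, we can choose $\mM$ so that $\det\mM$ is a positive multiple of $H$, up to a line bundle from $Y$ (see the appendix). The transform of $(\det\mM)^{-1}$ on $W$ is $\det\mF$, which is $g$-ample. So $W\cong X^+$. Conversely, if $W\cong X^+$ over $Y$, then $g$ is small by definition.

It remains to show that $g$ is small when $\Psi$ is an equivalence. Suppose instead that $D\subset g^{-1}(y)$ is an integral surface. Put $L=\det\mF$ and $P_k=\Psi(L^{-k})$ for $k=0,1,2$. For each closed point $x\in X$, the group
\[ \Hom(P_k,\mO_x[i])=\Hom(L^{-k},\Psi^{-1}(\mO_x)[i]) \]
vanishes for $i\gg0$. So $P_k$ is a perfect complex.

Over the locus where $f$ is an isomorphism, $\Psi$ is the identity. The complement of this locus in the normal variety $X$ has codimension two. Hence the class $\beta=[P_0]-2[P_1]+[P_2]$ has rank zero and trivial determinant.

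The complex $\Psi(\mO_D)$ is supported on the curve $f^{-1}(y)$. Its class is a combination of structure sheaves of points and of normalized components of this curve. By Riemann--Roch for curves, the Euler pairing of $\beta$ with each of these is zero. Therefore
\[ 0=\chi(\beta,\Psi(\mO_D))=\chi(\mO_D)-2\chi(L|_D)+\chi(L^2|_D)=L^2\cdot D. \]
This contradicts the ampleness of $L$ on $D$.
\end{proof}

\section{Log terminal threefolds}\label{sec:klt}

Let $f:X\to Y$ be a flopping contraction of log terminal threefolds. The canonical covering stack of $Y$ is
\[ \mY=\Big[\,\Spec_Y\bigoplus_{i\in\mathbb Z}\mO_Y(iK_Y)\ \Big/\ \CC^*\Big], \]
and $\mX$ is defined in the same way.

Over an open subset of $Y$ on which $mK_Y$ is trivial, we have $\mY=[Y'/\mu_m]$ and $\mX=[X'/\mu_m]$. Here $Y'$ and $X'$ are the cyclic covers defined by a trivialization of $mK_Y$ and by its pullback. They have canonical Gorenstein singularities \cite[Section 5.2]{KM}, and $X'\to Y'$ is a flopping contraction on each connected component. We call these $X'\to Y'$ the \emph{charts} of the representable morphism $f:\mX\to\mY$.

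By Proposition~\ref{blowup}, the formation of $W(X'/Y')$ commutes with \'etale base change. So these varieties glue to a stack $\mW$ with a representable morphism $g:\mW\to\mY$. Let $p$ and $q$ be the projections from $\mW\times_{\mY}\mX$ to $\mW$ and $\mX$, and put $\Psi=\R q_*\cL p^*$. On each chart this is the transform of Theorem~\ref{main}, by \eqref{psi}. For terminal $X$, these are the stack and the transform of \cite{AC}.

\begin{proof}[Proof of Theorem~\ref{klt}]
The assertions on the singularities of $\mW$ and on crepancy are \'etale local. They follow from Theorem~\ref{main}(1).

The stack $\mY$ is the quotient of a quasi-projective variety by a linearized action of $\CC^*$. So every coherent sheaf on $\mY$ is a quotient of a vector bundle. The construction \eqref{ext}, applied to the pullback of an $f$-very ample line bundle on $X$, therefore gives a bundle $\mM$ on $\mX$ which is admissible on every chart.

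Define $\mP$, $\Lambda$, $F$ and $\Theta$ as in Section~\ref{sec:mod}. The functor $\Theta$ is an equivalence. Indeed, it has the left adjoint $f^{-1}(-)\otimes^{\cL}_{f^{-1}\Lambda}\mP$, and both the boundedness of this adjoint and the invertibility of the unit and counit can be tested on charts.

On charts we also see that the base change map $g^*f_*\mP^*\to\R p_*q^*\mP^*$ identifies its target with the vector bundle $\mV=g^*(\mO_\mY\oplus F)/\text{torsion}$, and that $\R g_*\mEnd(\mV^*)=\Lambda$. The projection formula gives $\Theta\circ\Psi\cong\R g_*(\mV\otimes-)$.

The proof of Proposition~\ref{loc} uses only truncation triangles, the ascending chain condition, and statements that can be checked \'etale locally on the base. It thus applies to $g:\mW\to\mY$, and $\Psi$ is a Verdier localization.

We claim that $\ker\Psi=0$ if and only if the kernel is zero on every chart. A nonzero object of $\ker\Psi$ pulls back to a nonzero object of the kernel on some chart. Conversely, take a nonzero object of the kernel on a chart. It is supported over finitely many points of $Y'$. Its direct image under the finite \'etale map $W(X'/Y')\to[W(X'/Y')/\mu_m]$, extended by zero, is a nonzero object of $\ker\Psi$.

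By Theorem~\ref{main}(3), $\Psi$ is therefore an equivalence if and only if $g$ is small, if and only if each $W(X'/Y')$ is the flop of $X'\to Y'$. The cyclic cover of $X^+$ is small over $Y'$, and the transform of $-H$ is relatively ample on it. So it is the flop of $X'\to Y'$. This gives the last assertion.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Cones over fibered surfaces}
Let $V$ be a smooth projective surface with a fibration $\phi:V\to\PP^1$ having connected fibers, and put $N=\phi^*\mO(1)$. Let $H$ be a line bundle such that $H\otimes N^{-1}$ is very ample and
\[ H^1(V,H^m)=H^1(V,H^m\otimes N^{-1})=0\qquad\text{for }m\geq1. \]
Consider
\[ \widetilde Y=\Spec_V\bigoplus_{m\geq0}H^m,\qquad X=\Spec_{\PP^1}\bigoplus_{m\geq0}\phi_*H^m,\qquad Y=\Spec\bigoplus_{m\geq0}H^0(V,H^m). \]
The morphism $f:X\to Y$ contracts a copy of $\PP^1$ and is an isomorphism elsewhere. The Leray spectral sequence for $\phi$ shows that $f$ satisfies (B.1), and that the pullback $\mM$ of $\mO_{\PP^1}(1)$ is admissible. We have
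\[ F=\bigoplus_{m\geq1}H^0(V,H^m\otimes N^{-1}). \]
On $\widetilde Y$ this module generates the pullback of $H\otimes N^{-1}$. This line bundle is very ample on $V$, and $\widetilde Y$ is closed in $Y\times V$. So the birational morphism $\widetilde Y\to\Bl_FY$ is a closed embedding, hence an isomorphism. By Proposition~\ref{blowup}, $W=\widetilde Y$.

\begin{Ex}[the kernel can be nonzero]\label{exquadric}
Take $V=\PP^1\times\PP^1$ and $H=\mO(2,2)$. Then $X$ is a bundle of quadric cones over $\PP^1$, so it is canonical and Gorenstein. The cone $Y$ is Gorenstein, and $f$ is a flopping contraction. The moduli space $W$ is the total space of $\omega_V$, and $g$ contracts the zero section. By Theorem~\ref{main}(3), $\Psi$ is not an equivalence.
\end{Ex}

\begin{Ex}[log canonical threefolds]\label{exk3}
Take a smooth K3 surface $V\subset\PP^1\times\PP^2$ of bidegree $(2,3)$, and let $H=\mO(2,1)$. Then $X$ is a family of cones over plane cubics, so it has hypersurface singularities. The cone $Y$ is Gorenstein and log canonical, and $f$ is a flopping contraction. The exceptional divisor of $g$ has discrepancy $-1$, so $g$ is not crepant.

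Nor is $\Psi$ a localization. By Proposition~\ref{blowup} there is a natural isomorphism $\Hom(\mO_W,\mG)\cong\Hom(\mO_X,\Psi\mG)$. In particular $\mO_W$ is left orthogonal to $\ker\Psi$. If $\Psi$ were a localization, we would also have $\Hom(\mO_W,\mG)\cong\Hom(\Psi\mO_W,\Psi\mG)$ for all $\mG\in D^b(W)$. By essential surjectivity, the natural map $\mO_X\to\Psi\mO_W$ would then be an isomorphism. This would give $H^2(W,\mO_W)=H^2(X,\mO_X)=0$. But $H^2(W,\mO_W)$ contains $H^2(V,\mO_V)\neq0$.
\end{Ex}

\subsection{Dimension four}

\begin{Ex}\label{exfour}
Let $\CC^*$ act on $\CC[x_1,x_2,z_1,z_2,z_3]$ with weights $(1,3,-1,-1,-2)$. Let $Y$ be the affine quotient. Let $X$ and $X^+$ be the quotients of $\{x\neq0\}$ and $\{z\neq0\}$. The weights add up to zero, so $f:X\to Y$ is a flopping contraction of Gorenstein toric fourfolds. Its exceptional locus is the curve $\{z=0\}$. The only singular point of $X$ has type $\frac13(1,2,2,1)$, so $X$ and $Y$ are terminal.

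Write $\mO(k)$ for the sheaf of functions of weight $k$. On $X$, the sheaf $\mO(3)$ is an ample line bundle generated by $x_1^3$ and $x_2$. The local cohomology $H^2_{(x_1,x_2)}$ of the polynomial ring lives in weights at most $-4$, so $H^1(X,\mO(-3))=0$. Thus $\mM=\mO(3)$ is admissible.

Suppose that the normalization of $W$ were crepant over $Y$. It would be small, because $Y$ is terminal. By Proposition~\ref{blowup}, the transform of $\mO(-3)$ would be an ample line bundle on it, so it would be $X^+$. But $X^+$ has a point of type $\frac12(1,1,1,1)$ at which $\mO(-3)$ is not invertible. So Theorem~\ref{main}(1) fails in dimension four.
\end{Ex}

\appendix
\section{Perverse coherent sheaves}\label{app}

Let $f:X\to Y$ be a projective morphism of schemes of finite type such that
\begin{enumerate}
\item[(B.1)] $\R f_*\mO_X=\mO_Y$;
\item[(B.2)] the fibers of $f$ have dimension at most one.
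\end{enumerate}
Bridgeland's abelian category ${\rm Per}(X/Y)={}^{-1}{\rm Per}(X/Y)$ consists of the objects $\mE\in D^b(X)$ with cohomology in degrees $-1$ and $0$ such that $f_*H^{-1}(\mE)=0$ and $H^0(\mE)$ is $f$-generated \cite{Br,VdB}.

Suppose that $f$ is a birational morphism of quasi-projective varieties. A \emph{perverse point sheaf} is a quotient of $\mO_X$ in ${\rm Per}(X/Y)$ which has proper support and is numerically equivalent to the structure sheaf of a point. Its derived direct image is the structure sheaf of a point of $Y$. A family over $T$ is a complex on $T\times X$ whose derived fibers are perverse point sheaves, taken up to twisting by line bundles on $T$.

There is a fine moduli space $M(X/Y)$; see \cite[Theorem 3.8]{Br} and \cite[Appendix A]{Ch}. The \emph{distinguished component} $W=W(X/Y)$ is the reduced closure of the open subset of $Y$ over which $f$ is an isomorphism. By \cite[Proposition 4.2]{Ch}, the universal family on $W$ is $\mO_{W\times_YX}$, with the normalization used in Section~\ref{sec:mod}. Thus
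\begin{equation}\label{psi}
\Psi=\R q_*\cL p^*,
\end{equation}
where $p$ and $q$ are the projections from $W\times_YX$ to $W$ and $X$. This functor preserves bounded complexes \cite[Lemma 2.1]{Ch}.

\begin{Def}\label{adm}
A vector bundle $\mM$ on $X$ is \emph{admissible} if it is $f$-generated, $R^1f_*(\mM^*)=0$, and $\det\mM$ is $f$-ample.
\end{Def}

Such bundles exist whenever every coherent sheaf on $Y$ is a quotient of a vector bundle; compare \cite[Proposition 3.3.2]{VdB}. Let $H$ be an $f$-ample and $f$-generated line bundle. Represent $\R f_*(H^{-1})$ by a complex of quasi-coherent sheaves. Map a vector bundle $\mE$ to its $1$-cocycles so that $\mE\to R^1f_*(H^{-1})$ is surjective. By adjunction we obtain an extension
\begin{equation}\label{ext}
0\longrightarrow f^*\mE^*\longrightarrow\mM\longrightarrow H\longrightarrow0.
\end{equation}
The long exact sequences of \eqref{ext} and of its dual show that $\mM$ is admissible. Its determinant is $H$, up to a line bundle from $Y$.

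\begin{Thm}[Van den Bergh]\label{vdb}
Assume {\rm(B.1)} and {\rm(B.2)}. Let $\mM$ be admissible, and put $\mP=\mO_X\oplus\mM$ and $\Lambda=f_*\mEnd(\mP)$.
\begin{enumerate}
\item[\rm(1)] The functor $\R f_*(\mP^*\otimes-):D^b(X)\to D^b(\Lambda)$ is an equivalence. It identifies ${\rm Per}(X/Y)$ with the category of coherent right $\Lambda$-modules. The functor $\R f_*(\mP\otimes-):D^b(X)\to D^b(\Lambda^{\rm op})$ is also an equivalence.
\item[\rm(2)] If $f$ is a crepant birational morphism of normal Gorenstein varieties, then $\Lambda$ is a maximal Cohen--Macaulay $\mO_Y$-module.
\end{enumerate}
\end{Thm}

Part (1) is \cite[Propositions 3.2.7 and 3.3.1]{VdB}. Part (2) is \cite[Lemma 3.2.9 and Proposition 3.2.10]{VdB}.

\end{document}
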